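\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\SDj}{\mathrm{SD}(\vee)}
\newcommand{\Sg}{\mathrm{Sg}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\Lat}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\vc}[1]{\mathbf{#1}}

\title{The Loss of Robustly Solvable\\ Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm for a constraint satisfaction problem has loss $g$ if it violates at most a $g(\eps)$-fraction of the constraints of every $(1-\eps)$-satisfiable instance. Barto and Kozik obtained loss $O(\log\log(1/\eps)/\log(1/\eps))$ for all languages of bounded width, and Dalmau and Krokhin asked which languages admit polynomial loss. We give deterministic algorithms with loss $O(1/\log(1/\eps))$ for every language of bounded width, and with loss $O(\eps^{1/k})$ for every language satisfying the condition $\SDj$. Under the Unique Games Conjecture, the first bound is optimal whenever the second does not apply, and $k$ cannot be an absolute constant. The proof also confirms the conjecture of Larose and Tesson that $\SDj$ implies bounded pathwidth duality.
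\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem (CSP) may have no solution and yet admit an assignment that violates only a small fraction $\eps$ of its constraints. A robust algorithm has to find an assignment that is almost as good: its loss $g(\eps)$ must tend to zero with $\eps$. This paper studies how the best possible loss depends on the constraint language, that is, on the finite set of relations allowed in constraints.

The subject began with Zwick~\cite{Z98}, who obtained polynomial loss for 2-SAT and loss $O(1/\log(1/\eps))$ for Horn-$k$-SAT. Guruswami and Zhou~\cite{GZ} showed that the second bound is optimal for Horn-3-SAT under the Unique Games Conjecture (UGC). Linear equations have no robust algorithm unless P$=$NP, by H\aa stad's theorem~\cite{H01}.

Barto and Kozik~\cite{BK16} proved that every language of bounded width has a robust algorithm. Their loss is $O(\log\log(1/\eps)/\log(1/\eps))$ with randomness and $O(\log\log(1/\eps)/\sqrt{\log(1/\eps)})$ without it. They asked whether the double logarithm can be removed, and whether the deterministic bound can match the randomized one. Loss $O(1/\log(1/\eps))$ was known for languages of width~1~\cite{DK,KOTYZ}.

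Dalmau and Krokhin~\cite{DK} asked for a characterization of the languages with polynomial loss $O(\eps^{1/k})$, and whether $k$ can then be bounded by an absolute constant. They showed that under the UGC such a language must satisfy an algebraic condition called $\SDj$, which says that it simulates neither linear equations nor Horn-3-SAT. Polynomial loss was established for a family of width~1 languages in~\cite{DK}, and for all languages with a near-unanimity polymorphism by Dalmau, Kozik, Krokhin, Makarychev, Makarychev and Opr\v sal~\cite{NU}. More recent work treats promise problems~\cite{BCGPZ} and constraints of unbounded arity~\cite{BEM}.

The same condition appears in a conjecture of Larose and Tesson~\cite{LT}: languages satisfying $\SDj$ should have bounded pathwidth duality, which puts their CSPs in NL. Here, too, the near-unanimity case was known~\cite{BKW}.

This paper answers the two questions of Barto and Kozik and the two questions of Dalmau and Krokhin stated above, and confirms the conjecture of Larose and Tesson. The main step is a theorem about local consistency: under $\SDj$, a constant number of rounds of a natural propagation procedure decides satisfiability.

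\section{Preliminaries}

\subsection{CSP and robust algorithms}

A \emph{constraint language} $\Gamma$ is a finite set of relations on a finite set $D$. We assume that the relations are nonempty, since constraints with an empty relation can be set aside. An instance of $\CSP(\Gamma)$ is a list of constraints, each requiring a tuple of variables to lie in a relation from $\Gamma$. It is \emph{$(1-\eps)$-satisfiable} if some assignment violates at most an $\eps$-fraction of the list.

\begin{definition}
A polynomial-time algorithm for $\CSP(\Gamma)$ has \emph{loss} $g$ if, for every $\eps$ and every $(1-\eps)$-satisfiable instance, it returns an assignment violating at most a $g(\eps)$-fraction of the constraints. The algorithm is not given $\eps$. It is \emph{robust} if $g(\eps)\to0$ as $\eps\to0$.
\end{definition}

Passing to the core of $\Gamma$ does not change the optimum of any instance, so we assume that $\Gamma$ is a core. Constants in $O(\cdot)$ depend only on $\Gamma$.

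\subsection{Polymorphisms, bounded width and $\SDj$}

Let $\vc D$ be the algebra on $D$ whose operations are the idempotent polymorphisms of $\Gamma$. Let $\V$ be the class of finite algebras in the variety generated by $\vc D$. We denote members of $\V$ by their universes. Subalgebras ($A\le B$) are nonempty, $\Sg(X)$ is the subalgebra generated by $X$, and a \emph{polynomial} is a term operation with constants substituted for some variables.

The language $\Gamma$ has \emph{bounded width} if and only if $\V$ omits the types 1 and 2 of tame congruence theory~\cite{BK14}. In that case satisfiable instances can be recognized and solved in polynomial time~\cite{BJK}. We say that $\Gamma$ \emph{satisfies $\SDj$} if $\V$ omits the types 1, 2 and 5. Equivalently, no nontrivial quotient of a subalgebra of $\vc D$ is affine or term equivalent to a set or a semilattice (see~\cite{LT}). We use two consequences of $\SDj$.

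\begin{itemize}
\item[(A1)] There is a term $w$ of arity at least $3$ such that $\V$ satisfies
\[
w(y,x,\dots,x)=\dots=w(x,\dots,x,y)=:x\circ y,\qquad x\circ(x\circ y)=x\circ y .
\]
This is the special weak near-unanimity term of Mar\'oti and McKenzie~\cite{MM}.
\item[(A2)] If $S\in\V$ is simple and $\emptyset\ne Z\subsetneq S$, then there are $b\in Z$, $c\in S\setminus Z$ and a binary polynomial $\wedge$ of $S$ with $b\wedge b=b\wedge c=c\wedge b=b$ and $c\wedge c=c$.
\end{itemize}
Indeed, the algebra in (A2) has type 3 or 4. Its minimal sets therefore have two elements and carry both lattice operations as polynomials. They also connect $S$, so one of them meets both $Z$ and its complement \cite[Chapters 2, 4 and 5]{HM}.

\section{The problem and the results}

\subsection{The hardness results}

The following theorem combines the reductions of Dalmau and Krokhin with the lower bounds of H\aa stad and of Guruswami and Zhou.

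\begin{theorem}[\cite{DK,H01,GZ}]\label{thm:hard}
Assume \emph{P}$\ne$\emph{NP}. If $\Gamma$ does not have bounded width, then $\CSP(\Gamma)$ has no robust algorithm. If the UGC holds and $\Gamma$ does not satisfy $\SDj$, then $\CSP(\Gamma)$ has no algorithm with loss $o(1/\log(1/\eps))$.
\end{theorem}

A proof of the UGC has recently been announced~\cite{UGT}. We keep it as an explicit hypothesis, which is needed only for lower bounds.

\subsection{The missing algorithms}

Our main result supplies the matching algorithms.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a constraint language.
\begin{itemize}
\item[(i)] If $\Gamma$ has bounded width, then $\CSP(\Gamma)$ has a deterministic algorithm with loss $O(1/\log(1/\eps))$.
\item[(ii)] If $\Gamma$ satisfies $\SDj$, then $\CSP(\Gamma)$ has a deterministic algorithm with loss $O(\eps^{1/k})$, for some $k$ depending on $\Gamma$.
\end{itemize}
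\end{theorem}

Under the hypotheses of Theorem~\ref{thm:hard} there are thus exactly three possibilities. The loss is polynomial, or the optimal loss is $\Theta(1/\log(1/\eps))$, or there is no robust algorithm. The dependence of the exponent on the language is unavoidable.

\begin{theorem}\label{thm:exponent}
Assume the UGC and \emph{P}$\ne$\emph{NP}. For every $k\ge3$ there is a language $\Gamma_k$ satisfying $\SDj$ such that $\CSP(\Gamma_k)$ has no algorithm with loss $O(\eps^{c})$ for any $c>2/k$.
\end{theorem}

A language has \emph{bounded pathwidth duality} if every unsatisfiable instance admits a homomorphism from an unsatisfiable instance whose pathwidth is bounded by a constant. This is equivalent to definability of unsatisfiability in linear Datalog, and it implies membership in NL~\cite{Dal}.

\begin{theorem}\label{thm:nl}
If $\Gamma$ satisfies $\SDj$, then it has bounded pathwidth duality.
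\end{theorem}

\subsection{An overview of the proof}

Our algorithms follow the scheme of~\cite{KOTYZ,BK16}. They solve a relaxation, delete a few constraints so that the rest is locally consistent, and solve the rest exactly. We use Kozik's $pq$-consistency~\cite{Koz}, enforced in rounds. The values surviving $k$ rounds form the $k$-th \emph{layer}. Similar layered conditions appear in~\cite{BKW,NU}. An SDP solution lets us keep any constant number of layers nonempty at polynomial loss. So we have to show that a constant number is enough.

If two consecutive layers agree at a variable, we can \emph{pin} the variable to a value using Brady's stable subalgebras. The obstacle is that variables may lose values in every round, as they do for Horn-3-SAT. Under $\SDj$ we show that each variable either can be pinned for good, or can be made to lose fewer values. In the second case an algebraic threshold splits the variables into two groups. The first group has its domains reduced, and the second provably retains an extra value. A bounded number of such steps pins all the variables.

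\section{Tools and reductions}

\subsection{Reduction to functional instances}

A \emph{functional instance} is a finite multigraph without loops, with a domain $D_x$ at each vertex $x$ and a relation $R_e\subseteq D_x\times D_y$ on each edge $e=xy$. We require that
\begin{itemize}
\item each $D_x$ is a subalgebra of $\vc D$ or of a relation from $\Gamma$;
\item each $R_e$ is closed under the operations, and it or its converse is the graph of a partial function.
\end{itemize}
A \emph{solution} chooses a value in each domain so that all the edge relations hold. Only finitely many algebras occur as domains. Let $d$ be their maximum size. Replacing domains by subalgebras, and restricting the relations accordingly, gives another functional instance.

An instance of $\CSP(\Gamma)$ is translated as follows. Each variable becomes a vertex with domain $D$. Each constraint $((x_1,\dots,x_r),R)$ becomes a vertex with domain $R$, joined to each $x_i$ by the graph of the $i$-th projection. A $(1-\eps)$-satisfying assignment yields a choice of values violating an $O(\eps)$-fraction of the edges. Conversely, suppose that deleting a $\gamma$-fraction of the edges leaves a solvable instance. Then the constraints with no deleted edge are simultaneously satisfiable, and they form all but an $O(\gamma)$-fraction.

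\subsection{The SDP relaxation}\label{sec:sdp}

The relaxation of a functional instance has a vector $\vc x_a$ for each vertex $x$ and each $a\in D_x$. We write $\vc x_S=\sum_{a\in S}\vc x_a$. The conditions are:
\begin{itemize}
\item[(SDP1)] $\vc x_a\cdot\vc y_b\ge0$ for all $x,y,a,b$;
\item[(SDP2)] $\vc x_a\cdot\vc x_b=0$ for $a\ne b$;
\item[(SDP3)] all the vectors $\vc x_{D_x}$ equal the same unit vector.
\end{itemize}
The objective is to minimize the average, over the edges $e=xy$, of the \emph{error} $\eps_e=\sum_{(a,b)\notin R_e}\vc x_a\cdot\vc y_b$. A feasible solution within any inverse polynomial of the optimum can be found in polynomial time.

\subsection{Stable subalgebras}

We rely on the following theorem, which builds on Zhuk's strong subalgebras~\cite{Zh}. Yoshida~\cite{Yo} recently applied it to property testing.

\begin{theorem}[Brady {\cite[Definition 3.15.1 and Theorem 3.15.6]{Br}}]\label{thm:stable}
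Suppose $\Gamma$ has bounded width. Then some subalgebras $C$ of the algebras $A\in\V$ can be declared \emph{stable}, written $C\prec A$, so that $A\prec A$ and the following hold.
\begin{itemize}
\item[(S1)] If $C\prec B\prec A$, then $C\prec A$.
\item[(S2)] If $B,C\prec A$ and $B\cap C\ne\emptyset$, then $B\cap C\prec B$.
\item[(S3)] Images and preimages of stable subalgebras under surjective homomorphisms are stable.
\item[(S4)] Three pairwise intersecting stable subalgebras of $A$ have a common element.
\item[(S5)] Every $A\in\V$ has a one-element stable subalgebra.
\end{itemize}
\end{theorem}

We fix such a relation $\prec$. By (S1) and (S2), a nonempty intersection of stable subalgebras is stable. By induction using (S4), and then by (S5) and (S1), any pairwise intersecting stable subalgebras of $A$ share an element $a$ with $\{a\}\prec A$. By (S3), the image of a stable subalgebra of $A$ under a subdirect relation $R\le A\times B$ is stable in $B$.

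\section{Layers}

Throughout this section $\Gamma$ has bounded width and all instances are functional.

\subsection{Patterns and layers}

A \emph{pattern} is a walk in the instance, possibly of length zero. We write $p+q$ for concatenation, $-p$ for reversal and $jp$ for repetition. A \emph{realization} of $p$ assigns a value to each position so that consecutive values satisfy the relation of the edge between them. Different visits to one vertex may get different values.

Fix $J\ge1$ such that $R^J=R^{2J}$ for every binary relation $R$ on at most $d$ elements.

\begin{definition}
The \emph{layers} $P^0_x\supseteq P^1_x\supseteq\cdots$ are defined by induction, starting from $P^0_x=D_x$. A \emph{$k$-realization} is a realization with all values in the sets $P^k$. The set $S+_kp$ consists of the last values of the $k$-realizations of $p$ that start in $S$. Finally, $P^{k+1}_x$ consists of those $a\in P^k_x$ for which
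\[
a\in\{a\}+_k\big(J(p+q)+p\big)\quad\text{for all patterns $p,q$ from $x$ to $x$.}
\]
\end{definition}

Nonempty layers are subalgebras. We will use two further facts.
\begin{itemize}
\item[(L1)] If $a\in P^{k+1}_x$, then every pattern $p$ from $x$ has a $k$-realization starting at $a$. To see this, apply the definition to the closed pattern $p-p$.
\item[(L2)] If the domains are reduced to sets containing $P^j$, then the new layers $\tilde P$ satisfy $P^{j+k}\subseteq\tilde P^k\subseteq P^k$. This holds because the passage from one layer to the next is monotone.
\end{itemize}

\subsection{Pins}

\emph{Pins} on a set $Y$ of vertices are values $\alpha_y\in D_y$, $y\in Y$. They are
\begin{itemize}
\item \emph{compatible at level $k$} if $\alpha_{y'}\in\{\alpha_y\}+_kp$ for all $y,y'\in Y$ and all patterns $p$ from $y$ to $y'$;
\item \emph{firm at level $k$} if, for all $y\in Y$, we have $\alpha_y\in P^k_y$ and $\{\alpha_y\}\prec W$ whenever $P^k_y\le W\le D_y$.
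\end{itemize}
Both properties pass to lower levels. Compatible pins on all the vertices form a solution. The next lemma adapts the arguments for weak consistency in~\cite{Koz,Br}.

\begin{lemma}\label{lem:pin}
Let pins on $Y$ be compatible at level $k$ and firm at level $k+1$. Let $X$ be disjoint from $Y$, with $P^k_x=P^{k+1}_x\ne\emptyset$ for all $x\in X$. Then there are values $\alpha_x$, $x\in X$, such that $\{\alpha_x\}\prec P^k_x$ and the pins on $X\cup Y$ are compatible at level $k$.
\end{lemma}

\begin{proof}
Write $+$ for $+_k$. We consider pairs $(x,C)$ with $x\in X$ and $C\prec P^k_x$. Two such pairs $(x,C)$ and $(x',C')$, possibly equal, \emph{conflict} if $(C+p)\cap C'=\emptyset$ for some pattern $p$ from $x$ to $x'$. This relation is symmetric.

By (L1), the end values of the $k$-realizations of a pattern between vertices of $X$ form a subdirect relation. So $(x',C+p)$ is again such a pair. For a pattern $p$ from $y\in Y$ to $x\in X$, the relation is subdirect in $W\times P^k_x$ for some $W\supseteq P^{k+1}_y$. So $(x,\{\alpha_y\}+p)$ is such a pair too. The pairs of this last kind have no conflicts, because the pins are compatible. Extend them to a maximal family $\mathcal C$ without conflicts. By maximality, $(x,C)\in\mathcal C$ implies $(x',C+p)\in\mathcal C$.

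Fix $x\in X$ and put $\mathcal C_x=\{C:(x,C)\in\mathcal C\}$. Call $C\prec P^k_x$ \emph{undecided} if it meets every member of $\mathcal C_x$ but is not itself a member. Such a $C$ has no conflict with $\mathcal C$. By maximality it conflicts with itself, so $(C+p)\cap C=\emptyset$ for some closed pattern $p$. The set $C+p$ meets every $C'\in\mathcal C_x$, since $C$ meets $C'+(-p)$. It is not in $\mathcal C_x$, since it misses $C$. Hence it is undecided as well.

If an undecided set exists, then repeating this step produces a cycle. We get a nonempty $C$ and closed patterns $p,q$ with $(C+p)\cap C=\emptyset$ and $C+p+q=C$. But $C\subseteq P^{k+1}_x$ gives $C\subseteq C+J(p+q)+p=C+p$, a contradiction.

So there are no undecided sets. The members of $\mathcal C_x$ intersect pairwise, and hence share an element $\alpha_x$ with $\{\alpha_x\}\prec P^k_x$. This singleton is not undecided, so it belongs to $\mathcal C_x$. The resulting pins are compatible.
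\end{proof}

Taking $Y=\emptyset$ and $k$ so large that the layers have stopped shrinking, we recover a theorem of Kozik~\cite{Koz}: \emph{if all the layers are nonempty, then the instance has a solution}.

\subsection{Cacti}

Cacti are auxiliary instances whose vertices and edges are labelled by those of the given instance. They inherit domains and relations from the labels. When we speak of layers in a cactus, we mean the layers of the labels.

A \emph{$0$-cactus at $x$} is a single vertex, the root, labelled $x$. A \emph{$(k+1)$-cactus at $x$} is built in two steps. First take a root labelled $x$ and finitely many cycles that meet only in the root, each a copy of a pattern $5J(p+q)+p$ with $p,q$ from $x$ to $x$. Then attach a $k$-cactus, by its root, to every vertex obtained so far.

\begin{lemma}\label{lem:cactus}
\begin{itemize}
\item[(a)] For all $x$ and $k$ there is a $k$-cactus at $x$ all of whose solutions give the root a value in $P^k_x$.
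\item[(b)] Let $y$ be a vertex of a $k$-cactus $T$. There is a path $p$ in $T$ from the root to $y$ such that, for every $j$, the two end values of any $(j+k)$-realization of $p$ extend to a solution of $T$ within $P^j$.
\item[(c)] Every value in $P^{j+k+1}_y$ extends to a solution of $T$ within $P^j$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), use induction on $k$. Take one cycle witnessing the removal of each element of $P^k_x\setminus P^{k+1}_x$, and attach the $k$-cacti given by the induction hypothesis. Replacing $J$ by $5J$ does not change the relation defined by a cycle. Part (c) follows from (b) and (L1). For (b) we need a way to close cycles.

\begin{claim}\label{cl:close}
Let $p,q$ be patterns from $x$ to $x$ and let $w=p+q$. Every $(i+1)$-realization of an initial segment of $3Jw$, starting at $a$, extends to an $i$-realization of $5Jw+p$ from $a$ to $a$.
\end{claim}

We may assume that $w$ has positive length. Form a digraph whose nodes are the pairs (position on the cycle $w$, value in $P^i$ at that position). Its arcs are the realizations of single steps of $w$. A node with value in $P^{i+1}$ lies on a directed closed walk, by the definition of $P^{i+1}$ applied to a rotation of $w$. Since the instance is functional, an arc between two such nodes is the only arc leaving its tail or the only arc entering its head. So the arc lies on a directed closed walk too.

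The given realization therefore stays in one strong component, and it extends to a closed walk. Repeating this walk gives an $i$-realization of $NJw$ from $a$ to $a$, for some $N\ge4$. By the choice of $J$, its final part $(N-3)Jw$ can be replaced by a realization of $Jw$ with the same end values. Appending an $i$-realization of $Jw+p$ from $a$ to $a$ proves the claim.

We now prove (b) by induction, the case $k=0$ being trivial. In a $(k+1)$-cactus, $y$ lies in the $k$-cactus attached at some vertex $u$, which is the root or lies on a cycle. The reverse of $5J(p+q)+p$ has the same form, with $-p,-q$ in place of $p,q$. So Claim~\ref{cl:close} applies to the shorter arc from the root to $u$. Follow this arc, and continue by the path from $u$ to $y$ given by the induction hypothesis.

Consider a $(j+k+1)$-realization of this path. By the claim, its part on the arc extends to values in $P^{j+k}$ on all the cycles through the root. The induction hypothesis then fills in all the attached $k$-cacti within $P^j$, with the required value at $y$.
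\end{proof}

\begin{lemma}\label{lem:base}
Let $\{a\}\prec A$. Let $X$ be a set of vertices with $P^j_x=P^{j+k+1}_x=A$ for all $x\in X$, and suppose that the constant pins $a$ on $X$ are compatible at level $j+k+1$. Let $T$ be a $k$-cactus and let $I\ne\emptyset$ be the set of its vertices labelled from $X$. Then the solutions of $T$ within $P^j$, restricted to $I$, form a subdirect subalgebra of $A^I$ that contains $(a,\dots,a)$.
\end{lemma}

\begin{proof}
Reduce each domain of $T$ to the set of values taken there by these solutions. By Lemma~\ref{lem:cactus}(c) the new domains contain $P^{j+k+1}$. In particular they equal $A$ on $I$, which gives subdirectness.

Regard the reduced $T$ as an instance in its own right. Every value extends to a solution, so its own layers all equal its domains. The constant pins on $I$ are firm in it. They are also compatible, since patterns in $T$ are copies of patterns in the original instance. Lemma~\ref{lem:pin} extends them to a solution.
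\end{proof}

\section{A threshold from $\SDj$}

In this section $\Gamma$ satisfies $\SDj$.

\subsection{Conjunctions}

The following lemma is the only place where we need more than bounded width. Its first step is in the spirit of directed J\'onsson terms~\cite{KKMM}.

\begin{lemma}\label{lem:and}
Let $B\in\V$, $a\in Z\subsetneq B$ and $n\ge1$. There is an $n$-ary polynomial $q$ of $B$, using only the constant $a$, such that $q(B,\dots,B)\not\subseteq Z$, while $q(b_1,\dots,b_n)\in Z$ whenever some $b_i$ equals $a$.
\end{lemma}

\begin{proof}
The case $n=1$ is trivial, and we first treat $n=2$. Let $F\in\V$ be the free algebra on $x,y$, and put $\hat Z=\{u\in F:u(a,B)\subseteq Z\}$. Then $x\in\hat Z$ and $y\notin\hat Z$. Let $R\le F^3$ consist of the triples
\[
\big(t(x,x,y),\,t(x,y,x),\,t(x,y,y)\big),\qquad t\text{ a ternary term}.
\]
If such a triple has its first two entries in $\hat Z$ and its third outside, then $q=t(a,\cdot,\cdot)$ works. So suppose that this never happens.

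The relation $R$ contains $(x,u,u)$ and $(u,x,u)$ for every $u\in F$. Let $r$ be the arity of the term $w$ from (A1). Chain $r-1$ copies of $R$, identifying the third coordinate of each copy with the first coordinate of the next. After projecting out the identified coordinates we get $R'\le F^r\times F$ with two properties:
\begin{itemize}
\item if $(u_1,\dots,u_r;u)\in R'$ and all the $u_i$ are in $\hat Z$, then $u\in\hat Z$;
\item $(x,\dots,x,u,x,\dots,x;u)\in R'$ for every $u\in F$ and each of the $r$ positions.
\end{itemize}
Applying $w$ to these $r$ tuples gives $(x\circ u,\dots,x\circ u;u)\in R'$. Put $v=x\circ y$. The choice $u=y$ shows that $v\notin\hat Z$, and the choice $u=v$ shows that $(v,\dots,v;v)\in R'$.

Let $E\le F^2$ consist of the pairs $(b,c)$ for which $R'$ contains
\[
(b,\dots,b;b),\quad(c,\dots,c;c),\quad(c,b,b,\dots,b;c),\quad(b,c,b,\dots,b;c).
\]
If $(b,c)\in E$, then $(b,b),(c,c)\in E$, and hence $(b,u),(u,c)\in E$ for all $u\in\Sg(b,c)$. Call $(b,c)$ \emph{crossing} if $b\in\hat Z$ and $c\notin\hat Z$. The pair $(x,v)\in E$ is crossing. Choose a crossing pair $(b_0,c_0)\in E$ with $S=\Sg(b_0,c_0)$ minimal.

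Let $(b,c)\in S^2$ be any crossing pair. Then $(b,c_0)\in E$, so $\Sg(b,c_0)=S$ by minimality. Hence $(b,c)\in E$, and $\Sg(b,c)=S$ by minimality again. Thus no proper subalgebra of $S$ contains a crossing pair.

Let $\theta$ be a maximal proper congruence of $S$. Its classes are proper subalgebras by idempotence, so $\hat Z\cap S$ is a union of classes. Apply (A2) to $S/\theta$. We get a crossing pair $(b,c)\in S^2$ and a polynomial $\wedge$ of $S$ such that $b\wedge b$, $b\wedge c$ and $c\wedge b$ lie in $\hat Z$, while $c\wedge c$ does not. The relation $R'$ contains all constant tuples over $S$. It therefore contains the result of applying $\wedge$ to $(c,b,b,\dots,b;c)$ and $(b,c,b,\dots,b;c)$. This contradicts the first property of $R'$, and proves the case $n=2$.

Finally, suppose that $q$ works for $n$. The set $Z'=\{b:q(b,B,\dots,B)\subseteq Z\}$ contains $a$ and is not all of $B$. Let $q'$ be the binary polynomial for $Z'$. Then $q(q'(x_0,x_1),x_2,\dots,x_n)$ works for $n+1$.
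\end{proof}

\subsection{Thin and thick subalgebras}

For the rest of the section fix $A\le B\in\V$ and $a$ with $\{a\}\prec A$. Let $\Lat$ be the set of subalgebras $Q$ with $A\le Q\le B$.

\begin{definition}
For $Q\in\Lat$, let $Q^\flat$ be the smallest subalgebra $C\le Q$ such that $a\in C$ and $C\cap W\prec W$ whenever $A\le W\le Q$. We call $Q$ \emph{thin} if $Q^\flat=\{a\}$, and \emph{thick} otherwise.
\end{definition}

The smallest such $C$ exists, since the condition is satisfied by $Q$ and is preserved by intersections. The map $Q\mapsto Q^\flat$ is monotone. Hence members of $\Lat$ below a thin one are thin. The algebra $A$ is thin.

A \emph{system} is a subalgebra $M\le B^I$, with $I$ finite, such that $M\cap A^I$ is subdirect in $A^I$ and contains $(a,\dots,a)$. The projections $\pr_iM$ of a system lie in $\Lat$. Put
\[
M^\flat=\{s\in M:\ s_i\in(\pr_iM)^\flat\text{ for all }i\in I\}.
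\]

\begin{lemma}\label{lem:flat}
\begin{itemize}
\item[(a)] If $Q,V\in\Lat$, $V$ is thin and $Q^\flat\subseteq V$, then $Q$ is thin.
\item[(b)] For every system $M$ and every coordinate $j$ we have $\pr_j(M^\flat)=(\pr_jM)^\flat$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $A\le W\le Q$ and $C=Q^\flat\cap W$, so that $C\prec W$. Since $C=Q^\flat\cap(W\cap V)$, we also have $C\prec W\cap V$. Since $V$ is thin, $\{a\}\prec W\cap V$. Now (S2) gives $\{a\}\prec C$, and (S1) gives $\{a\}\prec W$.

(b) The inclusion $\subseteq$ is clear. Let $A\le W\le\pr_jM$ and $M_W=\{s\in M:s_j\in W\}$. This is a system with $\pr_jM_W=W$. For every $i$, the set $(\pr_iM)^\flat\cap\pr_iM_W$ is stable in $\pr_iM_W$, so its preimage is stable in $M_W$. All these preimages contain $(a,\dots,a)$. Their intersection $M^\flat\cap M_W$ is therefore stable in $M_W$. Projecting to the coordinate $j$ gives $\pr_j(M^\flat)\cap W\prec W$. The reverse inclusion follows from the minimality of $(\pr_jM)^\flat$.
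\end{proof}

Call a monotone map $\Phi:\Lat^n\to\Lat$ \emph{admissible} if, for all systems $M_1,\dots,M_n\le B^I$, there is a system $N\le\Sg(M_1\cup\dots\cup M_n)$ with
\[
\pr_iN=\Phi(\pr_iM_1,\dots,\pr_iM_n)\quad\text{for all }i\in I.
\]
The identity is admissible, and so are compositions of admissible maps. Every admissible map sends $(A,\dots,A)$ to $A$.

\begin{lemma}\label{lem:gate}
Let $Q\in\Lat$ be thick and let $n\ge1$. There is an admissible $\Phi:\Lat^n\to\Lat$ such that $\Phi(Q,\dots,Q)$ is thick, while $\Phi(Q_1,\dots,Q_n)$ is thin whenever all the $Q_i$ are contained in $Q$ and one of them is thin.
\end{lemma}

\begin{proof}
Put $V_0=A$. If $V_j$ is thin, then $Q^\flat\not\subseteq V_j$ by Lemma~\ref{lem:flat}(a). In that case apply Lemma~\ref{lem:and} to the algebra $Q^\flat$ and the set $Z=Q^\flat\cap V_j$. Call the resulting polynomial $q_j$, and put $V_{j+1}=\Sg(V_j\cup q_j(Q^\flat,\dots,Q^\flat))$. The sequence increases strictly, so it stops at a thick $V_l$ with $l\ge1$. Define
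\[
\Phi(Q_1,\dots,Q_n)=\Sg\Big(A\cup\bigcup_{j<l}q_j(Q_1^\flat,\dots,Q_n^\flat)\Big).
\]
Then $\Phi(Q,\dots,Q)=V_l$ is thick. If all $Q_i\le Q$ and some $Q_i^\flat$ is $\{a\}$, then the value of $\Phi$ is contained in the thin algebra $V_{l-1}$.

The map $\Phi$ is monotone. Given systems $M_1,\dots,M_n$, let $N$ be generated by $M_1\cap A^I$ and the sets $q_j(M_1^\flat,\dots,M_n^\flat)$. Here $q_j$ acts coordinatewise, and the constant tuple it needs lies in $M_1$. By Lemma~\ref{lem:flat}(b), the system $N$ has the required projections.
\end{proof}

\subsection{The threshold}

The next proposition divides the subsets of $\Lat$ into two classes. Informally, restricting coordinates of one class cannot force a coordinate of the other class into $A$.

\begin{proposition}\label{prop:threshold}
Suppose that $B$ is thick. There is a family $\N$ of subsets of $\Lat$, with $\{B\}\notin\N$, that has the following property.

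Let $M\le B^I$ be a system, $z\in I$ and $Y\subseteq I\setminus\{z\}$. Let nonempty sets $\U_y\subseteq\Lat$ be given for $y\in Y\cup\{z\}$, with $\U_z\notin\N$ and $\U_y\in\N$ for $y\in Y$. Assume that, for all $y\in Y\cup\{z\}$ and $Q\in\U_y$, the set $\pr_z\{s\in M:s_y\in Q\}$ contains a member of $\U_z$. Then some $s\in M$ has $s_z\notin A$ and $s_y=a$ for all $y\in Y$.
\end{proposition}

\begin{proof}
Say that an admissible map $\Psi$ \emph{kills} $\U\subseteq\Lat$ if $\Psi(Q_1,\dots,Q_m)$ is thin for some $Q_1,\dots,Q_m\in\U$. Consider the admissible maps for which $\Psi(B,\dots,B)$ is thick; the identity is one of them. Among these choose $\Psi$, of arity $m$ say, that kills the largest number of sets. Let $\N$ be the family of the sets it kills. Then $\{B\}\notin\N$, and every set containing $A$ is in $\N$. In particular $A\notin\U_z$, so $\pr_zM\ne A$. This settles the case $Y=\emptyset$.

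Let $|Y|=n\ge1$, and let $\Phi$ be given by Lemma~\ref{lem:gate} for $Q=\Psi(B,\dots,B)$. Form the admissible map $\Psi'=\Phi(\Psi,\dots,\Psi)$ on $n$ disjoint blocks of $m$ arguments, with the blocks indexed by $Y$. Its value at $(B,\dots,B)$ is thick. Its value is thin as soon as $\Psi$ is thin on one block. So $\Psi'$ kills every member of $\N$, and by the choice of $\Psi$ it kills nothing else. In particular it does not kill $\U_z$.

For each $y\in Y$ choose $Q_{y,1},\dots,Q_{y,m}\in\U_y$ on which $\Psi$ is thin. The algebras $M_{y,l}=\{s\in M:s_y\in Q_{y,l}\}$ are systems. Applying $\Psi'$ to them gives a system $N\le M$.

At a coordinate $y\in Y$, the map $\Psi$ is thin on the block indexed by $y$, so $\pr_yN$ is thin. At the coordinate $z$, every argument contains a member of $\U_z$, so $\pr_zN$ is thick. By Lemma~\ref{lem:flat}(a), $(\pr_zN)^\flat$ is not contained in $A$. By Lemma~\ref{lem:flat}(b), some $s\in N^\flat$ has $s_z\notin A$. This $s$ has the value $a$ at every $y\in Y$.
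\end{proof}

\section{Boundedly many layers suffice}

We can now prove the central result of the paper.

\begin{theorem}\label{thm:layers}
If $\Gamma$ satisfies $\SDj$, then there is a number $K$ such that every functional instance with $P^K_x\ne\emptyset$ for all $x$ has a solution.
\end{theorem}

\subsection{Applying the threshold}

\begin{lemma}\label{lem:split}
Let $A,a,X,j,k$ satisfy the hypotheses of Lemma~\ref{lem:base}. Suppose that $D_x=B$ for all $x\in X$, where $B$ is thick with respect to $A$ and $a$. Then there is $Y\subseteq X$ such that
\begin{itemize}
\item $P^{k+1}_y\ne B$ for all $y\in Y$;
\item after $D_y$ is reduced to $P^{k+1}_y$ for all $y\in Y$, the new layers satisfy $\tilde P^k_z\not\subseteq A$ for all $z\in X\setminus Y$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in X$ put
\[
\U_x=\{P^k_v+_kp:\ v\text{ is a vertex and }p\text{ is a pattern from $v$ to $x$}\}.
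\]
By (L1), every member of $\U_x$ contains $P^{k+1}_x$, which contains $A$. So $\U_x\subseteq\Lat$. Let $Y=\{x\in X:\U_x\in\N\}$, with $\N$ from Proposition~\ref{prop:threshold}. For $y\in Y$ we have $\U_y\ne\{B\}$, and hence $P^{k+1}_y\ne B$.

Let $z\in X\setminus Y$. Take a $k$-cactus $T$ at $z$ given by Lemma~\ref{lem:cactus}(a) for the reduced instance, and consider it with the original domains. Let $I$ be the set of its vertices labelled from $X$, and let $M\le B^I$ consist of the restrictions of its solutions. By Lemma~\ref{lem:base}, $M$ is a system.

Give each vertex in $I$ the set $\U$ of its label. Let $y\in I$ and $Q\in\U_y$, and let $p$ be the path to $y$ from Lemma~\ref{lem:cactus}(b). Then $Q+_k(-p)$ belongs to $\U_z$. By that lemma with $j=0$, each of its elements is the root value of a solution with value in $Q$ at $y$.

So Proposition~\ref{prop:threshold} applies. It gives a solution of $T$ with root value outside $A$ and with the value $a$ at every vertex labelled from $Y$. This solution respects the reduced domains, so its root value lies in $\tilde P^k_z$.
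\end{proof}

\subsection{Proof of Theorem~\ref{thm:layers}}

A \emph{$(K,r)$-state} is a functional instance with all $P^K_x$ nonempty, together with pins on some set of vertices, such that
\begin{itemize}
\item the pins are compatible and firm at level $K$;
\item $|D_x|-|P^K_x|<r$ for every unpinned vertex $x$.
\end{itemize}
An instance as in the theorem, with no pins, is a $(K,d)$-state. In a $(0,0)$-state every vertex is pinned, so the pins form a solution. It is thus enough to apply the following claim $d$ times.

\begin{claim}
For every $K'$ there is $K$ such that every $(K,r)$-state with $r\ge1$ can be turned into a $(K',r-1)$-state by reducing domains and adding pins.
\end{claim}

\begin{proof}
List as $1,\dots,n$ the finitely many triples $(B,A,a)$ in which $B$ is a possible domain and $\{a\}\prec A\le B$. Define $k_n,\dots,k_1$, in this order, and then $\Delta$, $j$ and $K$, by
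\[
k_t=K'+\sum_{u>t}(k_u+1),\qquad\Delta=\sum_{t=1}^n(k_t+1),\qquad j=K'+\Delta,\qquad K=j+2\Delta+1 .
\]
Below, $P$ and $D$ refer to the layers and domains of the given $(K,r)$-state.

Let $X$ be the set of unpinned vertices with $|D_x|-|P^j_x|=r-1$. For $x\in X$ we have $P^j_x=P^K_x$; call this algebra $A_x$. By Lemma~\ref{lem:pin} there are values $\alpha_x$, $x\in X$, with $\{\alpha_x\}\prec A_x$, that together with the existing pins are compatible at level $K-1$. Partition $X$ into sets $X_t$ according to the triple $(D_x,A_x,\alpha_x)$.

We process $t=1,\dots,n$ in turn. Let $(B,A,a)$ be the $t$-th triple.
\begin{itemize}
\item If $B$ is thin, add the pins $\alpha_x$, $x\in X_t$, to the state. By the definition of thinness they are firm at level $K$ in the original instance.
\item If $B$ is thick, apply Lemma~\ref{lem:split} to the current instance, with the set $X_t$ and with $k=k_t$. Carry out the reduction it provides. The vertices of $X_t$ stay unpinned.
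\end{itemize}
By (L2), the $i$-th layer of the current instance always lies between $P^{i+\Delta}$ and $P^i$. Since $j+k_t+1+\Delta\le K-1$, the hypotheses of Lemma~\ref{lem:split} hold each time it is used.

Let $\tilde P$ and $\tilde D$ refer to the final instance. Then $\tilde P^{K'}\supseteq P^j\supseteq P^{K-1}$. So these layers are nonempty, and all the pins of the state are compatible and firm at level $K'$. It remains to check that $|\tilde D_x|-|\tilde P^{K'}_x|<r-1$ for unpinned $x$. There are three cases.
\begin{itemize}
\item If $x\notin X$, then already $|D_x|-|P^j_x|<r-1$.
\item If $x\in X_t$ and its domain was reduced, then $\tilde D_x\subsetneq D_x$ and $\tilde P^{K'}_x\supseteq A_x$.
\item If $x\in X_t$ and its domain was not reduced, then after step $t$ its $k_t$-th layer had an element outside $A_x$. By (L2) and the choice of $k_t$, this element lies in $\tilde P^{K'}_x$. Hence $\tilde P^{K'}_x\supsetneq A_x$.
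\end{itemize}
This proves the claim and the theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nl}}

Take an unsatisfiable instance of $\CSP(\Gamma)$. By Theorem~\ref{thm:layers}, its functional translation has an empty layer $P^K_x$. By Lemma~\ref{lem:cactus}(a), some $K$-cactus $T$ has no solution. A $k$-cactus has a path decomposition with bags of size at most $2k+1$, all containing the root. To obtain it, walk around each cycle, insert the decompositions of the attached cacti along the way, and add the root to every bag.

In $T$, replace each vertex labelled by a constraint with a copy of that constraint on fresh variables. Then identify variables as the edges of $T$ prescribe. The first step multiplies the size of the bags by at most the maximum arity. The second step contracts edges, and so does not increase it. The result is an unsatisfiable instance of $\CSP(\Gamma)$ of bounded pathwidth, and the labels map it homomorphically to the given one. \qed

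\section{Robust algorithms}

Theorem~\ref{thm:main} is a consequence of the following statement, in which $\Gamma$ need not have bounded width.

\begin{theorem}\label{thm:core}
Suppose we are given a functional instance with $m$ edges and a solution of its SDP relaxation with average error at most $\eta$, where $1/m\le\eta\le1/4$. In deterministic polynomial time we can do either of the following.
\begin{itemize}
\item[(i)] Delete an $O(1/\log(1/\eta))$-fraction of the edges so that all the layers are nonempty.
\item[(ii)] For fixed $K$, delete an $O(K\eta^{1/(5K+1)})$-fraction of the edges so that all $P^K_x$ are nonempty.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main} using Theorem~\ref{thm:core}}

If the input is satisfiable, we solve it exactly. Otherwise $\eps\ge1/m$, where $m$ is the number of edges of its functional translation. Solve the relaxation to within $1/m$, and let $\eta$ be the larger of $1/m$ and the average error obtained. Then $\eta=O(\eps)$. If $\eta>1/4$, any assignment will do.

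Otherwise delete edges by Theorem~\ref{thm:core}. In case (i) the remaining instance has a solution by the remark after Lemma~\ref{lem:pin}. In case (ii), with $K$ from Theorem~\ref{thm:layers}, it has a solution by that theorem. Discard the constraints that lost an edge, and solve the rest exactly. \qed

\subsection{Proof of Theorem~\ref{thm:core}}

We first use randomness. The basic procedure modifies the two geometric steps of~\cite{BK16}, slicing by length and cutting by hyperplanes. It takes sets $H'_x\subseteq H_x\subseteq D_x$ and two numbers $\sigma,\rho>0$. For an edge $e$ traversed from $x$ to $y$ and for $S\subseteq H_x$, let $S^e$ be the set of elements of $H_y$ that are related by $R_e$ to an element of $S$.

\begin{itemize}
\item[1.] Choose $s,s'\in[0,1)$ uniformly and a standard Gaussian vector $\vc g$, all independently. Put
\[
h(\vc v)=\lfloor\|\vc v\|^2/\sigma+s\rfloor,\qquad f(\vc v)=\lfloor\vc g\cdot\vc v/\rho+s'\rfloor .
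\]
\item[2.] Delete $e$ if $h(\vc y_{S^e})<h(\vc x_S)$ for some direction of $e$ and some $S\subseteq H_x$.
\item[3.] Delete $e$ if $h(\vc y_{S^e})=h(\vc x_S)$ and $f(\vc y_{S^e})\ne f(\vc x_S)$ for some direction and some $S\subseteq H_x$.
\item[4.] Delete all edges at $x$ if $f(\vc x_S)=f(\vc x_{S'})$ for some $S,S'\subseteq H_x$ that differ in an element of $H'_x$.
\end{itemize}

\begin{claim}\label{cl:correct}
In the remaining instance, and after any further deletions of edges, $H\subseteq P^k$ implies $H'\subseteq P^{k+1}$.
\end{claim}

\begin{proof}
Compute $S+p$ using realizations within $H$. Let $x$ be a vertex with a remaining edge; for other vertices there is nothing to prove. Let $w$ be a pattern from $x$ to $x$, and let $U\subseteq H_x$ satisfy $U+w\subseteq U$.

As $U$ is propagated along $w$, the value of $h$ never decreases, by Step~2. It does not end above its initial value, because $U+w\subseteq U$. So it is constant, and by Step~3 so is the value of $f$. By Step~4, if an initial segment $w'$ of $w$ ends at $x$, then $U+w'$ and $U$ contain the same elements of $H'_x$.

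Now let $a\in H'_x$, let $w=J(p+q)$, and put $V=\{a\}+w$. Then $V+w=V$. Taking $U=\{a\}\cup V$ and $w'=w$ shows that $a\in V$. Taking $U=V$ and $w'=p$ then shows that $a\in V+p$, as required.
\end{proof}

We turn to the number of deleted edges. For fixed vectors $\vc u,\vc v$, the uniform shifts and the bound on the Gaussian density give
\begin{gather*}
\Pr[h(\vc v)<h(\vc u)]\le\frac{\max(0,\|\vc u\|^2-\|\vc v\|^2)}{\sigma},\\
\Pr[f(\vc u)\ne f(\vc v)]\le\frac{\|\vc u-\vc v\|}{\rho},\qquad
\Pr[f(\vc u)=f(\vc v)]\le\frac{\rho}{\|\vc u-\vc v\|}.
\end{gather*}
For $T=S^e$, put $\lambda=\vc x_S\cdot\vc y_{D_y\setminus T}$ and $\gamma=\vc x_{D_x\setminus S}\cdot\vc y_T$. As in~\cite{BK16}, (SDP2) and (SDP3) give
\[
\|\vc y_T\|^2-\|\vc x_S\|^2=\gamma-\lambda,\qquad\|\vc y_T-\vc x_S\|^2=\gamma+\lambda .
\]
In particular, Step~3 can apply to $S$ only if $\gamma-\lambda<\sigma$.

We always take $H_x=H_x(\tau):=\{a:\|\vc x_a\|^2\ge\tau\}$ for some $\tau\le1/d$. These sets are nonempty. We also delete beforehand all edges with $\eps_e\ge\tau$. Then \emph{each of the at most $d^2$ products $\vc x_a\cdot\vc y_b$ making up $\lambda$ is less than $\tau$}. Indeed, either $(a,b)\notin R_e$, or else $b\notin H_y$ and $\vc x_a\cdot\vc y_b\le\|\vc y_b\|^2<\tau$. Each edge involves $O(1)$ sets, so it is enough to bound the probabilities for fixed $S$ and $S'$.

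\medskip\noindent\textbf{Part (i).}
Let $n=\lfloor\frac12\log_2(1/\eta)\rfloor$, and consider the thresholds $\tau=2^{-i}/d$ for $1\le i\le n$. For an edge $e=xy$, let $\phi_e(\tau)$ be the maximum of $\min(\omega/\tau,\tau/\omega)^{1/2}$ over the nonzero numbers $\omega$ of the form $\vc x_a\cdot\vc y_b$, $\|\vc x_a\|^2$ or $\|\vc y_b\|^2$. Summing geometric series gives $\sum_\tau\phi_e(\tau)=O(1)$. We can therefore choose $\tau$ for which the average of $\phi_e(\tau)$ over the edges is $O(1/n)$.

Delete the edges with $\eps_e\ge\tau$, which form at most a $d\sqrt\eta$-fraction. Run the procedure with $H=H'=H(\tau)$, $\sigma=\tau$ and $\rho=\sqrt\tau$. By Claim~\ref{cl:correct} and induction, $H$ is contained in every layer.

We show that the procedure deletes $e$ with probability $O(\phi)$, where $\phi=\phi_e(\tau)$. We may assume that $\phi^2\le1/(2d^2)$. Each number $\omega$ as above is at most $\phi^2\tau$ or at least $\tau/\phi^2$. Hence $\lambda\le d^2\phi^2\tau\le\tau/2$.
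\begin{itemize}
\item Step~2 has probability at most $\lambda/\sigma\le d^2\phi^2$.
\item In Step~3 we have $\gamma<\sigma+\lambda<2\tau$. So all the products making up $\gamma$ are at most $\phi^2\tau$, and $\gamma+\lambda\le2d^2\phi^2\tau$. The probability is $O(\phi)$.
\item In Step~4 we have $\|\vc x_S-\vc x_{S'}\|\ge\sqrt\tau/\phi$. The probability is at most $\phi$.
\end{itemize}
The expected fraction of deleted edges is thus $O(1/n)$.

\medskip\noindent\textbf{Part (ii).}
Let $\delta=\eta^{1/(5K+1)}$, and put $\tau_k=\delta^{5(K-k)}/d$ for $0\le k\le K$. Delete the edges with $\eps_e\ge\tau_0$, which form at most a $d\delta$-fraction. For each $k<K$, run the procedure with
\[
H=H(\tau_k),\qquad H'=H(\tau_{k+1}),\qquad\sigma=\tau_k/\delta,\qquad\rho=\sqrt{\tau_k}/\delta^{3/2}.
\]
By Claim~\ref{cl:correct} and induction, $P^K_x\supseteq H_x(\tau_K)\ne\emptyset$ at the end. In the $k$-th run we have $\lambda\le d^2\tau_k$.
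\begin{itemize}
\item Step~2 has probability at most $\lambda/\sigma\le d^2\delta$.
\item In Step~3 we have $\gamma+\lambda<\sigma+2\lambda=O(\sigma)$. The probability is $O(\sqrt\sigma/\rho)=O(\delta)$.
\item Step~4 has probability at most $\rho/\sqrt{\tau_{k+1}}=\delta$.
\end{itemize}
The expected fraction of deleted edges is thus $O(K\delta)$.

\subsection{Derandomization}

We use conditional expectations, as Mahajan and Ramesh~\cite{MR} did for hyperplane rounding. In each run, the analysis bounds the number of deleted edges by the number of events that occur in a fixed list of length $O(m)$. For Step~3, the list contains the event $f(\vc y_{S^e})\ne f(\vc x_S)$ for those $S$ with $\gamma-\lambda<\sigma$. The events of Step~2 depend only on $s$, and the others only on $\vc g$ and $s'$.

As $s$ varies, the values of $h$ change at only $O(m)$ points, so we can find the best $s$ by search. For fixed $\vc g$, the event $f(\vc u)\ne f(\vc v)$ has probability $\min(1,|\vc g\cdot(\vc u-\vc v)|/\rho)$ over $s'$. The expected number $\Theta(\vc g)$ of the remaining events is a sum of $O(m)$ such terms and their complements. It is bounded by $O(m)$, and it is Lipschitz with constant $O(m/\rho)$. Note that $1/\rho$ is polynomial in $m$, because $\eta\ge1/m$.

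Fix the coordinates of $\vc g$ one at a time. The conditional expectation of $\Theta$ is a sum of one-dimensional Gaussian integrals, so it can be computed to any inverse polynomial accuracy. By the Lipschitz bound and the Gaussian tail bound, a grid of polynomial size contains a value of the next coordinate that raises it by at most any prescribed inverse polynomial. We thus find $\vc g$ with $\Theta(\vc g)\le\mathbb E\,\Theta+1$. The best $s'$ is then found by search.

Finite precision causes no difficulty. Claim~\ref{cl:correct} holds for any labels $h$ and $f$ of the pairs $(x,S)$, provided that $h$ is monotone in $S$. Sufficiently small numerical errors change the expected number of events by $O(1)$. The additional $O(1)$ edges per run form an $O(\eta)$-fraction. This completes the proof of Theorem~\ref{thm:core}. \qed

\subsection{Proof of Theorem~\ref{thm:exponent}}

We use a stratified version of Horn-3-SAT. Let $D=\{0,1\}^{\{0,\dots,k\}}$, and write $x^i$ for the $i$-th coordinate of $x\in D$. The language $\Gamma_k$ consists of the relations
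\[
x^i=0,\qquad x^i=1,\qquad x^i\to z^i\qquad(0\le i\le k),\qquad\quad x^i\wedge y^{i-1}\to z^i\qquad(1\le i\le k).
\]
The unary relations make it a core.

Let $g_j(x,y,z)$ act as $x\wedge y\wedge z$ on the coordinates below $j$, as $x\wedge(y\vee z)$ on the coordinate $j$, and as $x$ on the coordinates above $j$. It is a polymorphism. Indeed, if $i\le j$, then output $1$ on the coordinate $i-1$ means that all three inputs are $1$ there, and $g_j$ is monotone. If $i>j$, then it means that the first input is $1$ there, and the coordinate $i$ depends only on the first input.

Given a proper congruence of a subalgebra of $\vc D$, choose inequivalent elements $b,c$ at minimum Hamming distance. No element of the subalgebra lies strictly between them, so $\{b,c\}$ is closed under every $g_j$. If $b^j\ne c^j$, then $g_j$ acts on this pair as $x\wedge(y\vee z)$. This cannot happen in a set, a semilattice or an affine algebra. Hence $\Gamma_k$ satisfies $\SDj$.

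For the lower bound we use Raghavendra's theorem~\cite{Rag}. A solution of his relaxation consists of vectors satisfying (SDP2) and (SDP3), together with a distribution on the assignments to the variables of each constraint, whose marginals on pairs are the dot products. Its value is the average probability of satisfying a constraint. The theorem concerns an instance of $\CSP(\Gamma)$ with optimum at most $\beta$ and a solution of value at least $\beta'$. If one exists, then under the UGC it is NP-hard, for every $\xi>0$, to distinguish optimum at least $\beta'-\xi$ from optimum at most $\beta+\xi$.

Let $L$ be large. Each variable of our instance is used through one coordinate only, so we treat it as Boolean and set its other coordinates to $0$. The variable $y_0$ uses the coordinate $0$. For $1\le i\le k$, the variables $x_{i,j},z_{i,j},z'_{i,j}$ use the coordinate $i$, and we put $y_i=x_{i,L}$. The constraints are $y_0=1$, $y_k=0$, $x_{i,0}=1$, and
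\[
x_{i,j}\wedge y_{i-1}\to z_{i,j},\qquad z_{i,j}\to z'_{i,j},\qquad z'_{i,j}\to x_{i,j+1}\qquad(0\le j<L).
\]
There are $m=3kL+k+2$ of them and they are contradictory. The optimum is therefore at most $1-1/m$.

Let $\vc e,\vc u',\vc u_0,\dots,\vc u_k$ be orthonormal. We describe each variable by a vector $\vc w\perp\vc e$. The value $1$ gets the vector $(\vc e-\vc w)/(1+\|\vc w\|^2)$, and the value $0$ gets its difference from $\vc e$. These two vectors are orthogonal, and the value $1$ has probability $1/(1+\|\vc w\|^2)$. Computing dot products gives two facts.
\begin{itemize}
\item If $\vc w_z$ is the orthogonal projection of $\vc w_x$ to a line through the origin, then the vectors match a distribution that satisfies $x\to z$.
\item If $\vc w_x=t\vc u_i$, $\vc w_y=r\vc u_{i-1}$ and $\vc w_z=t\vc u_i+r\vc u_{i-1}+tr\vc u'$, then the vectors match the distribution in which $x,y$ are independent and $z=x\wedge y$.
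\end{itemize}
Put $\xi=(4/L)^{k/2}$, and give $y_0$ the vector $\sqrt\xi\,\vc u_0$. Give $x_{i,0}$ the zero vector. Suppose that $x_{i,j}$ has the vector $t\vc u_i$ and $y_{i-1}$ has $r\vc u_{i-1}$, with $t\ge0$ and $r>0$. Give $z_{i,j}$ the vector $\vc w_z$ from the second fact. Project it to the bisector of $\vc w_z$ and $\vc u_i$ to get the vector of $z'_{i,j}$. Project that to $\vc u_i$ to get the vector $t'\vc u_i$ of $x_{i,j+1}$. If $\theta$ is the angle between $\vc w_z$ and $\vc u_i$, then
\[
t'=\|\vc w_z\|\cos^2(\theta/2)=\frac{\|\vc w_z\|+t}{2},\qquad\text{and hence}\qquad t'^2\ge t^2+\frac{r^2}{4}.
\]
So the squared length of the vector of $y_i$ is at least $L/4$ times that of $y_{i-1}$, and for $y_k$ it is at least $1/\xi$. The constraints $y_0=1$ and $y_k=0$ fail with probability at most $\xi$ each, and the others never fail. The value of the solution is at least $1-\xi$.

It is therefore NP-hard to distinguish optimum at least $1-2\xi$ from optimum at most $1-1/m+\xi$. If $c>2/k$, then $\xi^c+\xi=o(1/L)$ as $L\to\infty$. For large $L$, an algorithm with loss $O(\eps^c)$ would make this distinction. \qed

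\subsection{Final remarks}

We have not determined the best exponent for an individual language satisfying $\SDj$, and the number $K$ produced by our proof is very large. We also do not know whether the exponent can be bounded by an absolute constant for languages with a majority polymorphism, a question raised in~\cite{NU}.

Kazda~\cite{Kaz} showed that linear Datalog can be replaced by symmetric Datalog for languages whose variety is congruence $n$-permutable. Together with Theorem~\ref{thm:nl}, this confirms the companion conjecture of~\cite{LT}: if $\V$ omits the types 1, 2, 4 and 5, then $\CSP(\Gamma)$ is solvable in logarithmic space.

\begin{thebibliography}{99}
\small
\bibitem{BK14} L. Barto and M. Kozik. Constraint satisfaction problems solvable by local consistency methods. \emph{J. ACM} 61, 2014.
\bibitem{BK16} L. Barto and M. Kozik. Robustly solvable constraint satisfaction problems. \emph{SIAM J. Comput.} 45, 2016. arXiv:1512.01157.
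\bibitem{BKW} L. Barto, M. Kozik and R. Willard. Near unanimity constraints have bounded pathwidth duality. \emph{LICS}, 2012.
\bibitem{BEM} N. Benedetto Proen\c ca, K. I. Encz and M. Mastrolilli. Robust approximation and the arity barrier at width two. arXiv:2609.37417, 2026.
\bibitem{Br} Z. Brady. Notes on CSPs and polymorphisms. arXiv:2210.07383.
\bibitem{BCGPZ} J. Brakensiek, L. Ciardo, V. Guruswami, A. Potechin and S. \v Zivn\'y. New algorithms and hardness results for robust satisfiability of (promise) CSPs. arXiv:2602.10368, 2026.
\bibitem{BJK} A. Bulatov, P. Jeavons and A. Krokhin. Classifying the complexity of constraints using finite algebras. \emph{SIAM J. Comput.} 34, 2005.
\bibitem{Dal} V. Dalmau. Linear Datalog and bounded path duality of relational structures. \emph{Log. Methods Comput. Sci.} 1, 2005.
\bibitem{NU} V. Dalmau, M. Kozik, A. Krokhin, K. Makarychev, Y. Makarychev and J. Opr\v sal. Robust algorithms with polynomial loss for near-unanimity CSPs. \emph{SIAM J. Comput.} 48, 2019. arXiv:1607.04787.
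\bibitem{DK} V. Dalmau and A. Krokhin. Robust satisfiability for CSPs: hardness and algorithmic results. \emph{ACM Trans. Comput. Theory} 5, 2013.
\bibitem{GZ} V. Guruswami and Y. Zhou. Tight bounds on the approximability of almost-satisfiable Horn SAT and exact hitting set. \emph{Theory Comput.} 8, 2012.
\bibitem{H01} J. H\aa stad. Some optimal inapproximability results. \emph{J. ACM} 48, 2001.
\bibitem{HM} D. Hobby and R. McKenzie. \emph{The Structure of Finite Algebras}. Contemp. Math. 76, AMS, 1988.
\bibitem{Kaz} A. Kazda. $n$-permutability and linear Datalog implies symmetric Datalog. \emph{Log. Methods Comput. Sci.} 14, 2018.
\bibitem{KKMM} A. Kazda, M. Kozik, R. McKenzie and M. Moore. Absorption and directed J\'onsson terms. In \emph{Don Pigozzi on Abstract Algebraic Logic, Universal Algebra, and Computer Science}, Springer, 2018.
\bibitem{Koz} M. Kozik. Solving CSPs using weak local consistency. \emph{SIAM J. Comput.} 50, 2021.
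\bibitem{KOTYZ} G. Kun, R. O'Donnell, S. Tamaki, Y. Yoshida and Y. Zhou. Linear programming, width-1 CSPs, and robust satisfaction. \emph{ITCS}, 2012.
\bibitem{LT} B. Larose and P. Tesson. Universal algebra and hardness results for constraint satisfaction problems. \emph{Theoret. Comput. Sci.} 410, 2009.
\bibitem{MR} S. Mahajan and H. Ramesh. Derandomizing approximation algorithms based on semidefinite programming. \emph{SIAM J. Comput.} 28, 1999.
\bibitem{MM} M. Mar\'oti and R. McKenzie. Existence theorems for weakly symmetric operations. \emph{Algebra Universalis} 59, 2008.
\bibitem{UGT} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, 2026.
\bibitem{Rag} P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? \emph{STOC}, 2008.
\bibitem{Yo} Y. Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371, 2026.
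\bibitem{Zh} D. Zhuk. Strong subalgebras and the constraint satisfaction problem. \emph{J. Mult.-Valued Logic Soft Comput.} 36, 2021.
\bibitem{Z98} U. Zwick. Finding almost-satisfying assignments. \emph{STOC}, 1998.
\end{thebibliography}

\end{document}
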